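# Cosmetic surgery on Montesinos knots and on knots of period two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no nontrivial Montesinos knot admits purely cosmetic surgeries. The main tool is a theorem on knots of period two, which also applies to chirally cosmetic surgeries and to knots in homology spheres. Separately, we show that Witten's conjecture on Donaldson and Seiberg–Witten invariants implies the purely cosmetic surgery conjecture for every knot in $S^3$.

## 1. Introduction

Two surgeries on a knot along distinct slopes are *purely cosmetic* if the resulting manifolds are orientation-preservingly homeomorphic. The purely cosmetic surgery conjecture says that no nontrivial knot in $S^3$ has such a pair.

### Previous results

Ichihara and Jong [IJ] proved the conjecture for alternating knots of twist number at least 7, for Montesinos knots of length at least 5, and for alternating Montesinos knots of length at least 4. They reduced the remaining Montesinos knots to explicit families (o1)–(o5) and (e1). Pretzel knots had been settled by Stipsicz and Szabó [SS].

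The strongest general constraints known are the following.

**Theorem 1.1 (known).** *Suppose a nontrivial knot $K\subset S^3$ admits purely cosmetic surgeries.*

1. *The slopes are $\pm2$, the genus of $K$ is two, $\Delta_K=1$, and $V_K(e^{2\pi i/5})=1$.*
2. *$(t-1)^5$ divides $V_K(t)-1$.*
3. *If $K$ is hyperbolic, so are $S^3_{\pm2}(K)$.*

Part 1 is due to Daemi, Lidman and Miller Eismeier [DLM, Corollary 1.4], building on work of Ni–Wu, Hanselman and Detcherry. It settles all alternating knots. Part 2 combines part 1 with obstructions of Boyer–Lines, Ichihara–Wu and Ito; see [IK, Proposition 2.3]. Part 3 combines part 1 with work of Ravelomanana; see [DLM, Remark 1.7].

For Montesinos knots, [JP] excludes (o5) and (e1) and leaves (o1)–(o4) open. The conditions above cannot finish the problem: infinitely many Montesinos knots satisfy all the genus and polynomial conditions of Theorem 1.1 (Example 3.4).

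### New results

**Theorem A.** *No nontrivial Montesinos knot admits purely cosmetic surgeries.*

A knot $K$ in an integral homology sphere $S$ has *period two* if it is preserved by a smooth orientation-preserving involution of $S$ whose fixed set is a circle disjoint from $K$. A *strong inversion* is a smooth orientation-preserving involution of $S$ that preserves $K$ and reverses its orientation.

**Theorem B.** *Let $K$ be a hyperbolic knot of period two in an integral homology sphere $S$, with exterior $M$. Assume that $(\mathbb Z/2)^2$ has no faithful smooth action on $S$ preserving $K$ and the orientation of $S$. Let $\gamma\ne\gamma'$ be slopes such that $M(\gamma)$ is hyperbolic and $H_1(M(\gamma))$ has finite even order.*

*Then every homeomorphism $M(\gamma)\to M(\gamma')$ reverses orientation. If one exists, an orientation-reversing diffeomorphism of $M$ takes $\gamma$ to $\gamma'$.*

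**Corollary B1.** *A hyperbolic knot in $S^3$ that has period two and is not strongly invertible admits no purely cosmetic surgeries.*

**Corollary B2.** *Let $K$ be a Montesinos knot of length at least three whose denominators are odd and pairwise distinct. No hyperbolic manifold with first homology of finite even order arises from two distinct slopes on $K$, even up to orientation.*

Theorems A and B and the corollaries are unconditional. I do not prove the full conjecture unconditionally, but I reduce it to a standard statement in gauge theory. Call a closed, connected, oriented smooth 4-manifold $X$ *standard* if $b_1=0$ and $b^+\geq3$ is odd. Witten's conjecture [FL, Conjecture 1.1] asserts that a standard $X$ of Seiberg–Witten simple type satisfies

$$
D_X^w\big((1+\tfrac x2)e^h\big)=2^{\,2+(7\chi+11\sigma)/4}\,e^{h\cdot h/2}\sum_{\mathfrak s}(-1)^{(w^2+c_1(\mathfrak s)\cdot w)/2}\,SW_X(\mathfrak s)\,e^{\langle c_1(\mathfrak s),h\rangle}. \tag{W}
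$$

Here $D^w_X$ is the Donaldson invariant, $x$ is the point class, and $h\in H_2(X;\mathbb R)$.

**Theorem C.** *If (W) holds for all standard 4-manifolds of Seiberg–Witten simple type, then no nontrivial knot in $S^3$ admits purely cosmetic surgeries.*

Feehan and Leness proved (W) assuming a hypothesis on local gluing maps for $SO(3)$ monopoles [FL, Corollary 1.3 and Hypothesis 3.1]. So that analytic hypothesis implies the full cosmetic surgery conjecture.

The proof of Theorem C takes from [DLM] the idea of composing isomorphisms from surgery triangles, and it takes symplectic caps from [KM1]. My interest in $SO(3)$ monopoles here was prompted by a recollection of an announced approach to the slopes $\pm2$ using them. I have no reference for that announcement and use no result from it. The new ingredient is a 2-adic argument using the power of 2 in (W).

## 2. Knots of period two

### Proof of Theorem B

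Suppose that $Y=M(\gamma)$ and $Y'=M(\gamma')$ are homeomorphic, by a map with orientation sign $\varepsilon$. In terms of the meridian $\mu$ and longitude $\lambda$, write

$$\gamma=p\mu+q\lambda,\qquad \gamma'=p\mu+q'\lambda .$$

Here $p=|H_1(Y)|>0$ is even, so $q\neq q'$ are odd. Let $A$ be the axis of the period, let $\ell=\operatorname{lk}(K,A)$, and let $E$ be the exterior of $K\cup A$.

**Step 1: the period fixes the surgery cores.** The quotient of $S$ by the period is an integral homology sphere, because the quotient map is onto on $\pi_1$. The preimage of a Seifert surface for the quotient knot is a Seifert surface for $K$. Hence $\ell$ equals the linking number downstairs, which is odd because $K$ is connected. It also follows that the period acts on $\partial M$ as translation by $\lambda/2$.

Modulo the lattice $H_1(\partial M)$ we have $\lambda/2=\gamma/2=\gamma'/2$. So the period extends over either filling torus as the rotation by $\pi$ about its core. We obtain involutions $\rho$ of $Y$ and $\rho'$ of $Y'$. The fixed set of each consists of $A$ and the surgery core, and has exterior $E$.

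By the orbifold theorem [BLP], $\rho$ and $\rho'$ are isometries of hyperbolic metrics on $Y$ and $Y'$. By Mostow rigidity there is an isometry $Y\to Y'$ of sign $\varepsilon$. Using it, regard both involutions as elements of the finite group $G=\operatorname{Isom}^+(Y)$.

**Step 2: an invariant norm.** The manifold $E$ is the exterior of a geodesic link in $Y$, so it is hyperbolic [Ko]. Its mapping class group is therefore finite. Choose a Euclidean norm on $H_1(E;\mathbb R)$ invariant under all diffeomorphisms of $E$.

The group $H_1(E)$ has basis $\mu,a$, where $a$ is the meridian of $A$, and $\lambda=\ell a$. We claim that

$$\text{the equalities }\ \|\gamma\|=\|a\|=\|\gamma'\|\ \text{ cannot both hold.} \tag{1}$$

Indeed, $\gamma-\gamma'=(q-q')\ell a$ has norm at least $2\|a\|$. But $\gamma$ and $\gamma'$ are linearly independent, so $\|\gamma-\gamma'\|<\|\gamma\|+\|\gamma'\|$. This proves (1).

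**Step 3: the involutions are conjugate in $G$.** An element centralizing $\rho$ preserves $\operatorname{Fix}(\rho)$. If it exchanges the two components, it induces a diffeomorphism of $E$ taking $\gamma$ to $\pm a$, so $\|\gamma\|=\|a\|$. The same holds for $\rho'$ and $\gamma'$. By (1), after interchanging the two slopes if necessary, the centralizer $C$ of $\rho$ preserves each component of $\operatorname{Fix}(\rho)$.

Then $C$ preserves a thin metric tube about the surgery core, and acts on its complement, a copy of $M$. On the boundary torus it acts by maps $y\mapsto\pm y+c$. Such an action extends over every Dehn filling and preserves the core. So $C$ acts faithfully on $(S,K)$, preserving the orientation of $S$. By hypothesis $C$ contains no $(\mathbb Z/2)^2$, and hence $\rho$ is its only involution.

Let $P$ be a Sylow 2-subgroup of $G$ containing $\rho$. The centre of $P$ lies in $C$ and contains an involution, so it contains $\rho$. Therefore $P\subset C$, and $P$ has only one involution. By Sylow's theorem, all involutions of $G$ are conjugate.

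**Step 4: conclusion.** By Step 3 there is a diffeomorphism $f:Y\to Y'$ of sign $\varepsilon$ taking $\operatorname{Fix}(\rho)$ to $\operatorname{Fix}(\rho')$. If it took the surgery core to $A$, the induced diffeomorphism of $E$ would send $\gamma\mapsto\pm a$ and $a\mapsto\pm\gamma'$. This contradicts (1).

So $f$ takes core to core, and induces a diffeomorphism of $M$ of sign $\varepsilon$ taking $\gamma$ to $\pm\gamma'$. Its action on $H_1(\partial M)$ preserves $\pm\lambda$, and has finite order because $M$ is hyperbolic. If $\varepsilon=+1$, this action has determinant 1 and so equals $\pm I$. Then the two slopes coincide, a contradiction. Hence $\varepsilon=-1$. ∎

### Proof of Corollary B1

By the Smith conjecture [MB], a finite group of orientation-preserving diffeomorphisms of $S^3$ preserving a nontrivial knot acts faithfully on that knot. A faithful action of $(\mathbb Z/2)^2$ on a circle contains a reflection, which here would be a strong inversion. So $K$ satisfies the hypotheses of Theorem B.

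By Theorem 1.1, a purely cosmetic surgery on $K$ would be hyperbolic with $H_1=\mathbb Z/2$. Theorem B excludes this. ∎

## 3. Montesinos knots

Write $K=M(\beta_1/\alpha_1,\dots,\beta_r/\alpha_r)$, with reduced fractions and $\alpha_i\ge2$. At most one $\alpha_i$ is even, since $K$ is a knot.

### Odd denominators

The following lemma is a case of the classical description of the symmetries of Montesinos knots, due to Boileau and Zimmermann. We include a proof.

**Lemma 3.1.** *Suppose $r\ge3$ and the $\alpha_i$ are odd and pairwise distinct. Then $K$ has period two, is not strongly invertible, is hyperbolic, and is not amphichiral.*

*Proof.* The double branched cover $\Sigma$ is Seifert fibred over the hyperbolic orbifold $S^2(\alpha_1,\dots,\alpha_r)$. Its fibres are the orbits of a circle action. The covering involution $\tau$ satisfies $\tau\theta\tau^{-1}=\theta^{-1}$ for $\theta\in S^1$ [BZ, Chapter 12].

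Let $\nu=-1\in S^1$. It acts freely, since all $\alpha_i$ are odd. It commutes with $\tau$, so it descends to an orientation-preserving involution of $S^3$ that preserves $K$ and has no fixed point on $K$. This involution does have fixed points in $S^3$, since $\nu\tau=i\tau i^{-1}$ has fixed points in $\Sigma$. So $K$ has period two.

Suppose $K$ has a strong inversion. Its two lifts, together with $\tau$ and the identity, form a group of order four fixing a point $y\in\operatorname{Fix}(\tau)$. The lifts reverse the axis of $\tau$ at $y$, so they are involutions and the group is $(\mathbb Z/2)^2$. By Meeks–Scott [MS], the group preserves a Seifert fibration of $\Sigma$. By uniqueness of the fibration, the base orbifold is the one above.

Some involution $v$ in this group preserves the orientation of the base. It fixes all $r\geq 3$ cone points, since their orders are distinct, so it induces the identity on the base. Hence $v$ preserves each fibre with its orientation. It therefore fixes the fibre through $y$ pointwise and rotates a transverse disc by $\pi$. That disc maps to the base as the quotient by a rotation group of odd order. So $v$ acts nontrivially on the base, a contradiction.

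A Montesinos knot is hyperbolic or a torus knot [Oe], and torus knots are strongly invertible. So $K$ is hyperbolic.

Finally, $\Sigma$ is a rational homology sphere, so the Euler number of its unique Seifert fibration is nonzero. Thus $\Sigma$ has no orientation-reversing homeomorphism, and $K$ is not amphichiral. ∎

**Proof of Corollary B2.** By Lemma 3.1 and the proof of Corollary B1, Theorem B applies to $K$. A pair of slopes as in the statement would give an orientation-reversing diffeomorphism of the exterior. By [GL] this extends to $S^3$, so $K$ would be amphichiral. ∎

### An even denominator

We use the HOMFLY polynomial with $v^{-1}P_{L_+}-vP_{L_-}=zP_{L_0}$ and $P_{\rm unknot}=1$. Put

$$x=v^{-2},\qquad \delta=(v^{-1}-v)/z,\qquad \Gamma_K(x)=P_K(v,0).$$

**Lemma 3.2.** *If $\Delta_K=1$ and $(t-1)^5\mid V_K-1$, then $(x-1)^5\mid\Gamma_K-1$.*

*Proof.* The polynomial $P_K-1\in\mathbb Z[v^{\pm2},z^2]$ vanishes at $z=v^{-1}-v$ for every knot. It vanishes at $v=1$ because $\Delta_K=1$. So

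$$P_K-1=(v^2-1)\big((v^{-1}-v)^2-z^2\big)\,R(v^2,z^2)$$

for some $R\in\mathbb Z[v^{\pm2},z^2]$.

Substitute $v=t$ and $z=t^{1/2}-t^{-1/2}$ to obtain $V_K-1$. The first two factors together vanish to order exactly 3 at $t=1$, so the last vanishes to order at least 2. Since $z^2=O((t-1)^2)$, also $R(t^2,0)=O((t-1)^2)$. Setting $z=0$ in the factorization gives the claim. ∎

Let $D_n$ be a link containing $n$ full twists of two antiparallel strands, with negative crossings when $n>0$. Let $D_\infty$ be obtained by smoothing one of these crossings. The skein relation gives

$$P(D_n)=x^nP(D_0)+(1-x^n)\,\frac{P(D_\infty)}{\delta},\qquad \nabla(D_n)=\nabla(D_0)-nz\nabla(D_\infty). \tag{2}$$

We also use a formula of Lickorish and Millett [LM]. If $L$ has $k$ components, all unknotted, then $P_L/\delta^{k-1}$ at $z=0$ equals $x^{-\operatorname{lk}(L)}$. Here $\operatorname{lk}(L)$ is the total linking number.

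The next lemma excludes the family (e1) of [IJ]. That exclusion also appears in [JP]; we give a short independent proof.

**Lemma 3.3.** *Let $a,b,c,m,n$ be nonzero integers and*

$$K=M\Big(\frac1{2a},\frac{2m}{4bm-1},\frac{2n}{4cn-1}\Big).$$

*If $\Delta_K=1$, then $(x-1)^5\nmid\Gamma_K-1$.*

*Proof.* The standard diagram has five antiparallel twist regions, with $a,b,m,c,n$ full twists in the convention of (2), after mirroring if necessary. Put

$$u=a+b,\qquad w=a+c,\qquad s=u+w.$$

Apply (2) to the regions $m$ and $n$. The four resulting links are the unknot and the pretzel links $P(2a,2b)$, $P(2a,2c)$ and $P(2a,2b,2c)$. These three links have unknotted components. Their total linking numbers are $-u$, $-w$ and $-(s-a)$, and their Conway polynomials are $-uz$, $-wz$ and $(uw-a^2)z^2$. Hence

$$\nabla_K=1+(mu+nw)z^2+mn(uw-a^2)z^4,$$

$$\Gamma_K=x^{m+n}+x^{u+n}(1-x^m)+x^{w+m}(1-x^n)+x^{s-a}(1-x^m)(1-x^n).$$

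Since $\Delta_K=1$, we have $uw=a^2$ and $u/n=-w/m=:k\neq0$.

Suppose that $(x-1)^5\mid\Gamma_K-1$, and put $x=e^h$. Then

$$\frac{\Gamma_K-1}{(1-x^m)(1-x^n)}=\frac{x^u-1}{x^{-n}-1}+\frac{x^w-1}{x^{-m}-1}+x^{s-a}-1=O(h^3).$$

We have the expansion

$$\frac{x^u-1}{x^{-n}-1}=-\frac un\Big(1+\frac{u+n}2h+\frac{2u^2+3un+n^2}{12}h^2\Big)+O(h^3),$$

and likewise for the second fraction. The vanishing of the coefficients of $h$ and $h^2$ gives

$$k(u-w)=s-2a, \tag{3}$$

$$6(s-a)^2=(2k+k^{-1})(u-w)s+3(s^2-2a^2). \tag{4}$$

Now $s-2a=b+c\ne0$, since otherwise $uw=a^2-b^2\neq a^2$. Also $(u-w)^2=(s-2a)(s+2a)$. So (3) gives $k^{-1}(u-w)=s+2a$, and (4) becomes

$$6(s-a)^2=(3s-2a)s+3s^2-6a^2.$$

Thus $s=6a/5$. This contradicts $s^2\ge4uw=4a^2$. ∎

### Proof of Theorem A

Suppose a nontrivial Montesinos knot $K$ admits purely cosmetic surgeries. By Theorem 1.1, $\det K=1$. So $K$ is not a two-bridge knot, and $r\ge3$. Since

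$$\det K=\Big|\sum_i\beta_i\prod_{j\ne i}\alpha_j\Big|,$$

the $\alpha_i$ are pairwise coprime.

If all $\alpha_i$ are odd, Lemma 3.1 and Corollary B1 give a contradiction.

Otherwise we use [IJ, Proposition 3.1 and Theorem 1.3], which rest on the Hirasawa–Murasugi genus formula. By these results, a Montesinos knot that has an even denominator and admits purely cosmetic surgeries lies in (e1); all the other surviving families have only odd denominators. So $K$ is as in Lemma 3.3. This contradicts Theorem 1.1 and Lemma 3.2. ∎

**Example 3.4.** Let $k>0$ with $k\equiv2\pmod5$. Put

$$(p,q,r)=(2k^2-1,\,1-2k,\,2k+1),\qquad b=(p-q)/2,$$

$$K=M\Big(\frac{2b}{2bp-1},\frac{2b}{2bq+1},\frac1r\Big).$$

This is a genus two knot in the family (o2). Since $pq+qr+rp=-1$, the pretzel knot $J=P(p,q,r)$ has $\Delta_J=1$, and so $(t-1)^3\mid V_J-1$. Applying (2) to the two regions with $\pm b$ full twists gives

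$$\Delta_K=1,\qquad V_K=1+\frac{(t^b-t^{-b})^2\,(1-V_J)}{t+2+t^{-1}}.$$

Since $5\mid b$, the knot $K$ satisfies every genus and polynomial condition in Theorem 1.1. The first example is $M(10/69,-10/29,1/5)$.

## 4. Proof of Theorem C

Write $Y_j=S^3_j(K)$. By Theorem 1.1, we may suppose that $K$ has genus two and that there is an orientation-preserving diffeomorphism $\varphi:Y_2\to Y_{-2}$.

We use $\varphi$ to build a self-cobordism that acts invertibly on instanton homology mod 2. We then insert many copies of it into a closed symplectic manifold. Formula (W) is used only in §4.4.

### 4.1. Instanton homology

Call a $U(2)$ bundle on a closed, connected, oriented 3-manifold $N$ *admissible* if $c_1$ is odd on some oriented surface. Let $I(N;R)$ denote its instanton homology, defined using determinant-one gauge transformations. It is the homology of a free complex of finite rank. We use three standard facts.

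**(F1) Gluing** ([Do], [KM2, §7]). Cobordisms carrying bundles induce maps, defined up to sign and compatible with composition. Suppose $X=X_L\cup_NX_R$, and $z_L,z_R$ are products of point and surface classes in the two pieces. Then $D^w_X(z_Lz_R)$ is the pairing of relative invariants $\psi_L(z_L)\in I(N;\mathbb Q)$ and $\psi_R(z_R)\in I(N;\mathbb Q)^*$.

**(F2) Floer's exact triangle** ([Sc, Theorem 2.1]). A surgery triad with admissible bundles gives an exact triangle, whose maps are induced by the 2-handle cobordisms. The bundles are described by a 1-cycle in the knot exterior, which may be chosen freely, with the surgery core added to it in one of the three fillings.

**(F3) Definite summands** (compare [DK, §9.3]). Let $W$ be a cobordism with admissible ends, and let $B$ be closed, simply connected and negative definite. The mod 2 map induced by $W\#B$ is zero if $c_1|_B\not\equiv0\pmod 2$. Otherwise it equals the map induced by $W$.

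Fact (F3) is the usual dimension count. When the neck is pinched, the limit on $W$ is irreducible and has nonnegative index, while charge $\kappa$ on $B$ adds $8\kappa$ to the index. So in index zero the limit on $B$ is projectively flat, hence projectively trivial. That connection is unobstructed and glues uniquely.

Put $N_j=Y_j\#T^3$ for $-2\le j\le2$, and $N_\infty=T^3$. On $T^3=\partial(T^2\times D^2)$, take $c_1$ to be pulled back from a generator of $H^2(T^2)$. On $Y_0$, take $c_1$ to be a generator of $H^2(Y_0)$. On the other $Y_j$, take the trivial bundle. The resulting bundles on the $N_j$ are all admissible.

Set $I_j=I(N_j;\mathbb F_2)$. The space $I_\infty$ has dimension 2. A cobordism between surgeries gives a map between these spaces, by summing it with $[0,1]\times T^3$ along an arc. We isotope $\varphi$ to match the balls used for the connected sums.

### 4.2. A self-cobordism

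Let $W_j:Y_j\to Y_{j+1}$ be the cobordism given by a $(-1)$-framed 2-handle along a meridian of $K$. In each triad $(S^3,Y_j,Y_{j+1})$, exactly one manifold has nonzero $H_1(\,\cdot\,;\mathbb F_2)$, and the choice of 1-cycle in (F2) lets us prescribe its bundle.

So for $j=-2,-1,0,1$, the cobordism $W_j$ with a suitable bundle induces a map $G_j:I_j\to I_{j+1}$ in an exact triangle with third term $I_\infty$. The $U(2)$ lifts chosen at the ends extend over $W_j$, because $H_1(W_j)=0$. Exactness gives

$$\dim\ker G_j+\dim\operatorname{coker}G_j=2. \tag{5}$$

Let $Z:N_0\to N_0$ be the cobordism obtained from

$$Y_0\xrightarrow{W_0}Y_1\xrightarrow{W_1}Y_2\xrightarrow{\ \varphi\ }Y_{-2}\xrightarrow{W_{-2}}Y_{-1}\xrightarrow{W_{-1}}Y_0 .$$

The intersection forms of $W_0$ and $W_{-1}$ are $(0)$, and those of $W_1$ and $W_{-2}$ are $(-2)$. Hence

$$\chi(Z)=4,\qquad\sigma(Z)=-2. \tag{6}$$

**Proposition 4.1.** *The map $T$ induced by $Z$ on the lattice $\Lambda=I(N_0;\mathbb Z)/\mathrm{torsion}$ has odd determinant.*

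*Proof.* Put $f=\varphi_*G_1G_0$ and $g=G_{-1}G_{-2}$. It suffices to show that $gf$ is invertible. For then the cone of the integral chain map is acyclic mod 2, so its homology is finite of odd order.

Let $U:S^3\to Y_{-2}$ be the trace of $(-2)$-surgery. Let $U':Y_2\to S^3$ be the trace of $(+2)$-surgery with its orientation reversed. Their second homology groups are generated by closed surfaces $F$ and $F'$ of square $-2$.

For $i=0,1$, give $U$ and $U'$ the bundles dual to $iF$ and $iF'$, trivialized away from these surfaces. They induce maps $a_i:I_\infty\to I_{-2}$ and $b_i:I_2\to I_\infty$. Define

$$a=(a_0,a_1):I_\infty^2\to I_{-2},\qquad b=(b_0,b_1)\circ\varphi_*^{-1}:I_{-2}\to I_\infty^2 .$$

*The map $ba$ is invertible.* Capping $U\cup_\varphi U'$ with two balls gives a simply connected, negative definite manifold $B$ with $b_2=2$. Its form has a basis $e_1,e_2$ with $e_i\cdot e_j=-\delta_{ij}$. Classes of square $-2$ have the form $\pm e_1\pm e_2$, so $F\equiv F'\not\equiv0\pmod2$.

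The entry $b_j\varphi_*^{-1}a_i$ is induced by $([0,1]\times T^3)\#B$, with $c_1|_B$ dual to $iF+jF'$. By (F3), it is zero if $i\ne j$ and invertible if $i=j$.

*We have $ga=0$.* The cobordism $U\cup W_{-2}\cup W_{-1}$ is described by $K$ with framing $-2$ and two $(-1)$-framed meridians. The meridians give embedded spheres $E_1,E_2$ of square $-1$. With suitable orientations, $F+E_1+E_2$ is the image of a generator of $H_2(Y_0)$.

For either bundle on $U$, the class $c_1$ is even on $F$ and odd on $F+E_1+E_2$. So it is odd on $E_1$ or $E_2$. The corresponding $\overline{\mathbb{CP}}{}^2$ summand forces $ga_i=0$, by (F3).

*We have $bf=0$.* Turned upside down, $W_0\cup W_1\cup U'$ is the cobordism just considered, for the mirror of $K$. The same argument applies.

By (5), for each of $f$ and $g$ the dimensions of the kernel and cokernel add up to at most 4. Since $\operatorname{im}a\subset\ker g$ has dimension 4, the map $g$ is onto and $\ker g=\operatorname{im}a$. Since $\ker b\supset\operatorname{im}f$ has codimension 4, the map $f$ is injective and $\operatorname{im}f=\ker b$. Finally, invertibility of $ba$ gives $I_{-2}=\operatorname{im}a\oplus\ker b$. So $gf$ is invertible. ∎

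### 4.3. Closed manifolds

By Gabai, $Y_0$ has a taut foliation with the capped genus two Seifert surface $R$ as a leaf. By Eliashberg–Thurston, $Y_0\times[-1,1]$ then has a symplectic form with weakly convex boundary, for which $R$ is symplectic.

Every weakly convex boundary component has a symplectic cap, by Eliashberg's theorem. The cap can be chosen to have $H_1=0$ and to contain a *tight surface*, meaning a surface of genus $g$ and square $2g-2>0$. See [KM1, §3.1], in particular the proofs of Lemmas 11 and 14.

Cap the end $Y_0\times\{-1\}$ in this way. Join the result to the disc cotangent bundle $D^*T^2$ by a Weinstein 1-handle. This gives a weak symplectic filling $X_L$ of $N_0$. Close it with a second such cap $X_R$, obtaining a closed symplectic manifold $(X_0,\omega)$. Its canonical class $\kappa$ satisfies

$$\langle\kappa,R\rangle=2,\qquad \kappa|_{H_2(T^3)}=0,\qquad[\omega]|_{H_2(T^3)}=0. \tag{7}$$

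The bundle on $N_0$ extends over $X_L$ and $X_R$. Indeed, the two caps have $H_1=0$, and the chosen class on $T^3$ extends over $D^*T^2$. Define

$$X_n=X_L\cup\underbrace{Z\cup\dots\cup Z}_{n}\cup X_R ,$$

and let $w_n$ be the first Chern class of the glued bundle.

Since $Z$ consists of 2-handles, $H_1(X_n)$ is generated by loops in the $T^3$ summand. These can be pushed through the copies of $Z$ into $X_R$, where they bound. So $H_1(X_n)=0$.

The number $b^+(X_0)$ is odd because $X_0$ is symplectic. It is at least 2 because of the two tight surfaces. By (6), $b^+(X_n)=b^+(X_0)+n$. So $X_n$ is standard for even $n$.

When $b_1=0$ and $b^+>1$, the adjunction inequality of [OS] states that

$$|\langle c_1(\mathfrak s),\Sigma\rangle|+\Sigma\cdot\Sigma+2d(\mathfrak s)\le2g(\Sigma)-2$$

whenever $SW(\mathfrak s)\neq0$, $g(\Sigma)>0$ and $\Sigma\cdot\Sigma\ge0$. Here $d(\mathfrak s)$ is the dimension of the moduli space. Taking $\Sigma$ tight shows that $X_n$ has Seiberg–Witten simple type.

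### 4.4. The contradiction

Now assume (W). Let $H\subset H_2(X_0;\mathbb Z)$ be the image of $H_2(X_L)\oplus H_2(X_R)$.

**Lemma 4.2.** *There are $h\in H$ and $d\ge0$ such that $D^{w_0}_{X_0}\big((1+\frac x2)h^d\big)\neq0$.*

*Proof.* By Taubes [Ta], $SW(\kappa)=\pm1$, and $\kappa$ is the only basic class $\kappa'$ with $\kappa'\cdot[\omega]=\kappa\cdot[\omega]$.

Suppose a basic class $\kappa'$ agrees with $\kappa$ on $H$. By Mayer–Vietoris, $\kappa'-\kappa$ is rationally Poincaré dual to a class $jR+\theta$ from $N_0$, with $\theta\in H_2(T^3;\mathbb Q)$. This class has square zero. Simple type and (7) give

$$0=\kappa'^2-\kappa^2=4j .$$

So $j=0$. By (7) again, $\kappa'\cdot[\omega]=\kappa\cdot[\omega]$, and hence $\kappa'=\kappa$.

Thus the exponential $e^{\kappa}$ does not cancel when (W) is restricted to $H\otimes\mathbb R$. Some homogeneous part of the Donaldson series is then a nonzero polynomial on $H\otimes\mathbb R$, and it is nonzero at some point of $H$. ∎

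Fix such $d$ and $h=h_L+h_R$. The same sum defines an integral class in every $X_n$. For even $n$, put

$$q_n=D^{w_n}_{X_n}\big((1+\tfrac x2)h^d\big).$$

By (F1),

$$q_n=\pm\sum_i\binom di\Big\langle\psi_R\big((1+\tfrac x2)h_R^{d-i}\big),\;T^n\psi_L(h_L^i)\Big\rangle .$$

The relative invariants do not depend on $n$. Clearing their denominators gives a positive integer $m$ and a homomorphism $\Phi:\operatorname{End}(\Lambda)\to\mathbb Z$ such that

$$mq_n=\pm\Phi(T^n),\qquad\Phi(1)\ne0. \tag{8}$$

On the other hand, for integers $A$ and $B$, the $d$-th derivative of $\exp(At^2/2+Bt)$ at $t=0$ is an integer. By (6), each copy of $Z$ increases $(7\chi+11\sigma)/4$ by $3/2$. So (W) gives

$$q_n\in2^{\,c+3n/2}\,\mathbb Z \tag{9}$$

for even $n$, where $c$ is independent of $n$.

Fix $k\geq1$. By Proposition 4.1, $T$ is invertible on the finite group $\Lambda/2^k\Lambda$. So $T^n\equiv1\pmod{2^k}$ for arbitrarily large even $n$. For large such $n$, (8) and (9) give

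$$\Phi(1)\equiv\Phi(T^n)\equiv0\pmod{2^k}.$$

Since $k$ is arbitrary, $\Phi(1)=0$. This contradicts (8) and proves Theorem C. ∎
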